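\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide,enumerate}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\V}{\mathcal{V}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mean}{mean}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\gr}{gr}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}

\title[Green functions for arbitrary polynomial mappings]{Green functions and escape rates for arbitrary polynomial mappings of $\cc^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be any dominant polynomial mapping of $\cc^k$ with first dynamical degree $\lambda>1$. We construct a nonzero plurisubharmonic function $G\geq0$ of almost logarithmic growth such that $G\circ f=\lambda G$. It follows that the escape rate to infinity exists and equals $\lambda$ outside a set of density zero. The growth of $G$ can be made logarithmic if $\deg f^n=O(\lambda^n)$, or if $f$ has algebraic coefficients. No algebraic stability, properness or spectral gap is assumed.
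\end{abstract}

\maketitle

\section{Introduction}

The study of a polynomial mapping of $\cc^k$ usually starts by turning the growth of its degrees into a plurisubharmonic (psh) function, from which invariant currents and measures are later derived. This step has so far relied on a good description of the mapping at infinity, and for $k\geq3$ such a description is available only for special classes. Here we carry it out for all polynomial mappings. We deduce that the first dynamical degree is always the rate at which a typical distant point goes to infinity.\\

The setting is as follows. Let $f:\cc^k\to\cc^k$ be a dominant polynomial mapping, let $d_n=\deg f^n$, and let $\lambda=\lambda_1=\lim d_n^{1/n}$ be its first dynamical degree. The {\sl escape rate} of a point $z$ is
$$\ell(z)=\lim_{n\to\infty}\big(1+\log^+\norm{f^n(z)}\big)^{1/n},$$
when the limit exists. The corresponding upper limit never exceeds $\lambda$. The question is whether the value $\lambda$ is attained, and by how many points.

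When $f$ is algebraically stable on $\pp^k$, that is $d_n=\lambda^n$, the answer comes from the Green function $\lim\lambda^{-n}\log^+\norm{f^n}$; see Sibony \cite{sib} and Guedj--Sibony \cite{gs}. For a class of algebraically generic mappings, Dinh and Sibony \cite{ds} showed that $\ell$ takes finitely many values. Dinh, Dujardin and Sibony \cite{dds} then found mappings of $\cc^2$ whose indeterminacy points produce a whole interval of rates below $\lambda$. In dimension two, the valuative theory of Favre and Jonsson \cite{fj1,fj2} provides a good compactification for every polynomial mapping.

In higher dimension much has been learned about the degrees themselves. Dang and Favre \cite{df} proved that $d_n\sim c\lambda^n$ when $\lambda_1^2>\lambda_2$, where $\lambda_2$ is the second dynamical degree. Under that condition they also constructed an invariant valuation for proper mappings; see Abboud--Xie \cite{ax} for the non proper case. Hu \cite{hu} proved that $d_n/\lambda^n$ always grows at most polynomially. Over $\overline{\mathbb Q}$, Matsuzawa and Xie \cite{mx} found orbits whose heights grow at rates arbitrarily close to $\lambda$. For a general complex mapping, however, it does not seem to have been known whether even one orbit escapes at rate $\lambda$.

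The following statement gathers theorem \ref{thm_green}, proposition \ref{prop_density} and theorem \ref{thm_log}.

\begin{theo}\label{main}
Let $f$ be a dominant polynomial mapping of $\cc^k$ with $\lambda>1$. There is a psh function $G\geq0$ on $\cc^k$, not identically zero, with the following properties.
\begin{enumerate}[i.]
\item $G\circ f=\lambda G$, and $G(z)\leq C_\gamma(1+\log^+\norm z)^{1+\gamma}$ for every $\gamma>0$.
\item The escape rate exists and equals $\lambda$ at every point where $G>0$. There are $C,c>0$ such that
$$\vol\{z:\ \norm z\leq R,\ G(z)=0\}\leq CR^{2k-c}\quad\text{for all }R\geq1.$$
\item If $d_n=O(\lambda^n)$, or if the coefficients of $f$ are algebraic numbers, $G$ can moreover be chosen so that $G(z)\leq C(1+\log^+\norm z)$. In the first case one may take the upper semicontinuous regularization of $\limsup\lambda^{-n}\log^+\norm{f^n}$.
\end{enumerate}
\end{theo}

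Item iii.\ covers all algebraically stable mappings of $\pp^k$ that are polynomial, and all polynomial mappings with $\lambda_1^2>\lambda_2$. We do not know whether logarithmic growth can be achieved when $d_n/\lambda^n$ is unbounded and the coefficients are transcendental.

The difficulty is that the coefficients of top degree in $f^n$ could be so small that $d_n$ is not visible on any fixed ball. We therefore work with the degree of a psh function {\sl at a finite scale}. Intersection theory gives an inequality between the degrees of $P$, $P\circ f^m$ and $P\circ f^{2m}$, valid for every polynomial $P$. It is a dual counterpart of the recursive inequalities of Xie \cite{xie}. The main point is that this inequality persists for all psh functions at all scales beyond a fixed one (theorem \ref{thm_transfer}). It can then be iterated indefinitely on a fixed ball.

Item iii.\ needs a different argument. A fixed point theorem on dual complexes yields a periodic valuation at infinity. Near it, the leading terms of the iterates are governed by a single rational map, which keeps them from being too small.\\

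In \S\ref{sec_scale} we introduce degrees at a finite scale and state theorem \ref{thm_transfer}. The Green function is constructed in \S\ref{sec_green}. The two technical theorems used there are proved in \S\ref{sec_proofs}, and \S\ref{sec_appl} collects some consequences.

\section{Degrees at a finite scale}\label{sec_scale}

We assume from now on that $\lambda>1$. Since $(d_n)$ is submultiplicative, $d_n\geq\lambda^n$. We use the norm $\norm z=\max|z_i|$ and write
$$B_r=\{\norm z<e^r\},\qquad u=\log^+\norm z,\qquad u_n=u\circ f^n.$$
Psh functions are never identically $-\infty$. For a psh function $h$ on $\cc^k$ and $r>0$, put
$$M_r(h)=\sup_{B_r}h,\qquad \sigma_r(h)=\frac{M_r(h)-M_0(h)}{r}.$$
We call $\sigma_r(h)$ the {\sl degree of $h$ at scale $r$}. As $M_r(h)$ is convex and nondecreasing in $r$, this quantity is nonnegative and nondecreasing in $r$. For instance $\sigma_r(u_n)$ increases to $d_n$.

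Fix $\rho\geq1$ with $f(B_0)\subset B_\rho$. Then
\begin{equation}\label{eq_step}
M_0(u_{n+1})\leq M_\rho(u_n)=M_0(u_n)+\rho\,\sigma_\rho(u_n),
\end{equation}
and therefore
\begin{equation}\label{eq_upper}
u_n\leq d_nu+\rho\sum_{j<n}d_j.
\end{equation}
In particular $\limsup(1+u_n)^{1/n}\leq\lambda$ everywhere. We will also use the submean inequality in the form
\begin{equation}\label{eq_mean}
M_r(h)\leq C_k\mean_{B_{r+1}}h\qquad\text{for psh }h\geq0.
\end{equation}

For a dominant polynomial mapping $g$ and $0\leq p\leq k$, let $\deg_p g$ be the degree of the preimage of a generic affine subspace of codimension $p$. We set $\deg_{k+1}g=0$. The dynamical degrees $\lambda_p=\lim(\deg_pf^n)^{1/n}$ exist \cite{rs} and form a log-concave sequence. Recall the reverse Khovanskii--Teissier inequality, due to Xiao, Popovici and Lehmann--Xiao (see \cite{jl}): for nef classes $L,L',B$ on a projective variety of dimension $k$,
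\begin{equation}\label{eq_rkt}
(B^k)\,(L^p\cdot L'^{\,k-p})\leq\binom kp\,(L^p\cdot B^{k-p})\,(B^p\cdot L'^{\,k-p}).
\end{equation}

\begin{prop}\label{prop_alg}
Let $g$ be a dominant polynomial mapping of $\cc^k$ and $1\leq p\leq k$. Every nonzero polynomial $P$ satisfies
$$\deg(P\circ g)\leq C_k\,\frac{(\deg_pg)^2}{\deg_p(g^2)}\left(\frac{\deg_{p-1}g}{\deg_pg}\,\deg(P\circ g^2)+\frac{\deg_{p+1}g}{\deg_pg}\,\deg P\right).$$
\end{prop}

\begin{proof}
We may assume that $P$ is not constant. Take a smooth projective compactification of $\cc^k$ on which $\mathrm{id}$, $g$, $g^2$ extend to morphisms to $\pp^k$, and $P\circ g^2$ extends to a morphism to $\pp^1$. Let $H_0,H_1,H_2$ and $D$ be the pull backs of the divisors at infinity by these four morphisms. They are nef, and $D^2=0$. With $e=\deg_kg$ we have
$$H_1^iH_0^{k-i}=\deg_ig,\quad H_2^iH_1^{k-i}=e\deg_ig,\quad H_2^iH_0^{k-i}=\deg_i(g^2),\quad DH_1^{k-1}=e\deg(P\circ g).$$
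Moreover $D\leq(\deg P)H_2$ and $D\leq\deg(P\circ g^2)H_0$ as divisors.

Let $1/t$ be the expression between large parentheses in the statement, and let $B=H_1+tD$. Expanding the powers of $B$ and using the two bounds on $D$, we get
$$H_2^pB^{k-p}\leq(k+1)\,e\deg_pg,\qquad B^pH_0^{k-p}\leq(k+1)\deg_pg,\qquad B^k\geq te\deg(P\circ g).$$
It remains to apply (\ref{eq_rkt}) with $L=H_2$ and $L'=H_0$.
\end{proof}

The next theorem carries such an inequality from polynomials to psh functions. What matters is that $r_0$ does not depend on $h$. The proof is given in \S\ref{subs_transfer}.

\begin{thm}\label{thm_transfer}
Let $g$ be a dominant polynomial mapping of $\cc^k$ and let $a,b\geq1$. Suppose that
\begin{equation}\label{eq_hyp}
a\deg(P\circ g)\leq\max\big(\deg(P\circ g^2),\ b\deg P\big)
\end{equation}
for every nonzero polynomial $P$. Then there is $\Lambda\geq2$ with the following property. For every $\eta>0$ there is $r_0$ such that, for all $r\geq r_0$ and all psh functions $h$ on $\cc^k$,
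$$a\,\sigma_{ar}(h\circ g)\leq\max\big(\sigma_r(h\circ g^2),\ b\,\sigma_{br}(h)\big)+\eta\,\sigma_{\Lambda r}(h).$$
\end{thm}

We apply this to an iterate of $f$. Let $p$ be the largest index such that $\lambda_p=\lambda^p$. By log-concavity $\lambda_p/\lambda_{p-1}=\lambda$, and
$$\mu:=\max(1,\lambda_{p+1}/\lambda_p)<\lambda.$$

\begin{prop}\label{prop_weights}
Let $\mu<s<\lambda$ and $0<\gamma\leq1$. There are constants $C$ and $r_0$ with the following property. If $(w_n)_{n\geq0}$ are positive weights with $w_n\leq s^{1+\gamma}w_{n+1}$ and $\sum w_nd_n<\infty$, then $W(r)=\sum w_n\sigma_r(u_n)$ satisfies
$$W(tr)\leq Ct^\gamma\,W(r)\quad\text{and}\quad W(r)\geq C^{-1}\sum_n w_ns^n\qquad(r\geq r_0,\ t\geq1).$$
\end{prop}

\begin{proof}
Put $g=f^m$, $a=2s^m$ and $b=a^2/8$, with $m$ large. In proposition \ref{prop_alg}, the total coefficient of $\deg(P\circ g^2)$ is $\lambda^{-m}e^{o(m)}$, and that of $\deg P$ is at most $\mu^me^{o(m)}$. For large $m$ they are smaller than $1/(2a)$ and $b/(2a)$ respectively, so (\ref{eq_hyp}) holds. We also require that $a\geq3$ and that
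\begin{equation}\label{eq_start}
d_{n+m}>s^md_n\quad\text{for }0\leq n<m.
\end{equation}
This is possible because $d_{n+m}\geq\lambda^{n+m}$ and $\max_{n<m}d_n/\lambda^n=e^{o(m)}$.

To absorb the error term in theorem \ref{thm_transfer} we average over larger scales. Let
$$y_n(r)=\sum_{i\geq0}a^{-i}\sigma_{a^ir}(u_n)=\sigma_r(u_n)+a^{-1}y_n(ar).$$
This function of $r$ increases to $\frac a{a-1}d_n$, and $y_n(ar)\leq ay_n(r)$. Choose an integer $L$ with $a^L\geq\Lambda$ and take $\eta=a^{-L}$, so that $\eta\,y_n(\Lambda r)\leq y_n(r)$. Apply theorem \ref{thm_transfer} to $u_n$ at the scales $a^ir$ and sum. Since $b+1\leq a^2/4$, we obtain for $r\geq r_0$
\begin{equation}\label{eq_rec}
a\,y_{n+m}(ar)\leq y_{n+2m}(r)+\frac{a^2}4\,y_n(a^2r).
\end{equation}

We claim that, after increasing $r_0$,
\begin{equation}\label{eq_key}
y_{n+m}(r)\geq\frac a2\,y_n(ar)\qquad\text{for all }n\geq0,\ r\geq r_0.
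\end{equation}
For $n<m$ this follows from (\ref{eq_start}). If it holds for $n$, we use it at the scale $ar$ to bound the last term of (\ref{eq_rec}) by $\frac a2y_{n+m}(ar)$. This gives (\ref{eq_key}) for $n+m$, and proves the claim. We may also assume that $y_n(r_0)\geq1$ for $n<m$. Then (\ref{eq_key}) gives $y_n(r)\geq s^{n-m}$ for all $n$ and all $r\geq r_0$.

Let $Y=\sum w_ny_n$, which is finite. By (\ref{eq_key}) and the assumption on the weights,
$$Y(ar)\leq s^{-m}\sum_nw_ny_{n+m}(r)\leq s^{\gamma m}\,Y(r)=(a/2)^\gamma\,Y(r).$$
Hence $Y(r)=W(r)+a^{-1}Y(ar)\leq W(r)+Y(r)/2$. So $W\leq Y\leq2W$ on $[r_0,\infty)$, and both estimates follow.
\end{proof}

\section{The Green function}\label{sec_green}

\subsection{Construction}
We average the functions $u_n$ with weights close to $\lambda^{-n}$. They are tilted so that the first terms become negligible, as in Patterson's construction of conformal measures \cite{pat}.

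\begin{thm}\label{thm_green}
There is a psh function $G\geq0$, $G\not\equiv0$, such that $G\circ f=\lambda G$ and $G\leq C_\gamma(1+u)^{1+\gamma}$ for every $\gamma>0$. Moreover $M_{2r}(G)\leq CM_r(G)$ for all large $r$.
\end{thm}

\begin{proof}
Fix $s_1\in(\mu,\lambda)$ with $s_1^2>\lambda$. Let $r_*\geq\rho$ be a radius given by proposition \ref{prop_weights} for $s=s_1$ and $\gamma=1$. Let $\e>0$ satisfy $\lambda e^\e\leq s_1^2$ and $e^\e\leq\sqrt\lambda$. For an integer $N$, put
$$w_n=\lambda^{-n}e^{-\e|n-N|},\quad\text{so that}\quad\lambda e^{-\e}\leq w_n/w_{n+1}\leq\lambda e^\e.$$
Then
\begin{equation}\label{eq_doubling}
W(tr)\leq Ct\,W(r)\qquad(r\geq r_*,\ t\geq1).
\end{equation}
Here and below $C$ is independent of $\e$ and $N$.

Apply proposition \ref{prop_weights} again, with $s=\max(s_1,\lambda e^{-\e/2})$ and $\gamma=1$. At some radius independent of $N$ we get $W\geq c_\e w_Ns^N\geq c_\e e^{-\e N/2}$. By (\ref{eq_doubling}) the same holds at $r_*$, with another $c_\e>0$. Since $w_0=e^{-\e N}$, we can fix $N=N(\e)$ so that $w_0\leq\e W(r_*)$. Multiplying the weights by a constant, we assume
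$$W(r_*)=1,\qquad w_0\leq\e.$$

By (\ref{eq_upper}) the series $U_\e=\sum w_nu_n$ converges locally uniformly. Since $U_\e\circ f=\sum_{n\geq1}w_{n-1}u_n$,
\begin{equation}\label{eq_almost}
\lambda e^{-\e}(U_\e-\e u)\leq U_\e\circ f\leq\lambda e^\e U_\e.
\end{equation}
Let $Z=\sum w_nM_0(u_n)$. We multiply (\ref{eq_step}) by $w_n$ and sum, using $M_0(u)=0$ and $w_n\geq\sqrt\lambda\,w_{n+1}$. This gives $\sqrt\lambda\,Z\leq Z+\rho$, so $Z\leq C$. With (\ref{eq_mean}) we deduce that for $r\geq r_*$
\begin{equation}\label{eq_twosided}
M_r(U_\e)\leq Z+rW(r)\leq CrW(r),\qquad rW(r)\leq C\mean_{B_{r+1}}U_\e.
\end{equation}
By (\ref{eq_doubling}) and (\ref{eq_twosided}), the functions $U_\e$ are locally uniformly bounded, and their means on $B_{r_*+1}$ stay away from zero. Along a sequence $\e\to0$ they converge in $L^1_{loc}$ to a psh function $G\geq0$, $G\not\equiv0$. By (\ref{eq_almost}), $G\circ f=\lambda G$ almost everywhere outside the critical set of $f$. Both sides are psh, so they agree everywhere.

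Given $0<\gamma\leq1$, choose $s\in(\mu,\lambda)$ with $s^{1+\gamma}>\lambda$. Proposition \ref{prop_weights} applies to our weights as soon as $\e$ is small. Together with (\ref{eq_doubling}) it gives $W(r)\leq C_\gamma r^\gamma$ for $r\geq r_*$, whence $M_r(G)\leq C_\gamma r^{1+\gamma}$. Finally, for $r\geq r_*+1$, (\ref{eq_doubling}) and (\ref{eq_twosided}) give
$$M_{2r}(U_\e)\leq C(r-1)W(r-1)\leq C'\mean_{B_r}U_\e.$$
The last assertion follows by passing to the limit.
\end{proof}

\subsection{The generic escape rate}

\begin{prop}\label{prop_density}
Let $G$ be any function with the properties listed in theorem \ref{thm_green}. Then $\ell(z)=\lambda$ whenever $G(z)>0$. The proportion of $B_r$ on which $G$ vanishes is $O(e^{-cr})$ for some $c>0$.
\end{prop}

\begin{proof}
If $G(z)>0$, the inequality $\lambda^nG(z)=G(f^n(z))\leq C_\gamma(1+u_n(z))^{1+\gamma}$, valid for every $\gamma>0$, gives $\liminf(1+u_n(z))^{1/n}\geq\lambda$. The opposite bound follows from (\ref{eq_upper}).

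Write $M_r=M_r(G)$. For large $r$, convexity gives $M_{r+1}-M_r\leq(M_{2r}-M_r)/r\leq CM_r/r$. Hence the psh functions
$$h_r(z)=\frac r{CM_r}\big(G(e^rz)-M_r\big)$$
satisfy $M_0(h_r)=0$ and $M_1(h_r)\leq1$. They form a relatively compact family in $L^1_{loc}(B_1)$. By uniform exponential integrability \cite[\S4.4]{hor}, $\int_{B_0}e^{-\alpha h_r}$ is bounded for some $\alpha>0$. Since $h_r(z)=-r/C$ whenever $G(e^rz)=0$, Chebyshev's inequality concludes the proof.
\end{proof}

\subsection{Logarithmic growth}
The estimate needed when $d_n/\lambda^n$ is bounded is the following. Its proof occupies \S\S\ref{subs_val}--\ref{subs_leading}.

\begin{thm}\label{thm_lower}
If $d_n=O(\lambda^n)$, there are $r>0$ and $N\geq1$ such that $M_r(u_n)\geq\lambda^n$ for every multiple $n$ of $N$.
\end{thm}

\begin{thm}\label{thm_log}
If $d_n=O(\lambda^n)$, or if $f$ has algebraic coefficients, the function in theorem \ref{thm_green} can be chosen so that $G\leq C(1+u)$. In the first case $G=(\limsup\lambda^{-n}u_n)^*$ is such a choice.
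\end{thm}

\begin{proof}
It is enough to find a nonzero psh function with $0\leq G\leq C(1+u)$ and $G\circ f=\lambda G$. Indeed such a function is not constant, so $M_r(G)/r$ has a finite positive limit, and $M_{2r}(G)\leq CM_r(G)$ for large $r$.

Suppose that $d_n=O(\lambda^n)$. By (\ref{eq_upper}), $G=(\limsup\lambda^{-n}u_n)^*$ is psh and bounded by $C(1+u)$. The relation $G\circ f=\lambda G$ holds almost everywhere, hence everywhere. If $G$ were zero, Hartogs' lemma would give $M_r(u_n)=o(\lambda^n)$ for every $r$, contrary to theorem \ref{thm_lower}.

Suppose now that $f$ is defined over a number field. At each place $v$, the coefficients of $f^n$ have absolute value at most $\exp(\rho_v\sum_{j<n}d_j)$, where $\rho_v=0$ for all but finitely many $v$. At an Archimedean place this is (\ref{eq_upper}) for a conjugate of $f$. At the other places it follows from $f^{n+1}=f^n\circ f$ and the ultrametric inequality. We apply the product formula to a nonzero coefficient of degree $d_n$, and then Cauchy's inequality. This gives
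$$M_r(u_n)\geq rd_n-C\sum_{j<n}d_j.$$
For $s>\lambda$, let $V_s=\sum s^{-n}u_n\big/\sum s^{-n}d_n$. Since $\sum_ns^{-n}\sum_{j<n}d_j=(s-1)^{-1}\sum_n s^{-n}d_n$, we have $V_s\leq u+C$ and $C_k\mean_{B_{r+1}}V_s\geq r-C$, uniformly in $s$. Also $\sum s^{-n}d_n\to\infty$ as $s\to\lambda$, because $d_n\geq\lambda^n$. As in theorem \ref{thm_green}, any cluster value of $V_s$ is nonzero and invariant.
\end{proof}

\section{From degrees to sup norms}\label{sec_proofs}

We now prove theorem \ref{thm_transfer} (\S\ref{subs_transfer}) and theorem \ref{thm_lower} (\S\S\ref{subs_val}--\ref{subs_leading}). Both proofs reduce matters to polynomials of bounded degree, by the approximation method of Demailly \cite{dem}.

\subsection{Proof of theorem \ref{thm_transfer}}\label{subs_transfer}
Choose $\Lambda\geq2$ such that
$$B_{br}\cup g(B_{ar})\cup g^2(B_r)\subset B_{\Lambda r/2}\qquad\text{for all }r\geq1,$$
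and fix an integer $q\geq(k\Lambda+1)/\eta$. Constants may depend on $g,a,b,q$, but not on $h$ or $r$.

We first show that polynomials $P$ of degree at most $2q$ satisfy
\begin{equation}\label{eq_finite}
\sup_{B_{ar}}|P\circ g|\leq C\max\Big(\sup_{B_r}|P\circ g^2|,\ \sup_{B_{br}}|P|\Big).
\end{equation}
The space of these polynomials is filtered by $\deg P$ and by $\deg(P\circ g^2)$. Like any two filtrations of a finite dimensional space, they admit a common adapted basis $(P_i)$. Write $P=\sum c_iP_i$. The linear form $c_i$ vanishes on $\{P:\deg P<\deg P_i\}$, so it is a linear combination of the coefficients of $P$ of degree at least $\deg P_i$. The same argument applies to the second filtration. Cauchy's inequalities then give
$$|c_i|\,e^{br\deg P_i}\leq C\sup_{B_{br}}|P|,\qquad|c_i|\,e^{r\deg(P_i\circ g^2)}\leq C\sup_{B_r}|P\circ g^2|.$$
Since $|P_i\circ g|\leq Ce^{ar\deg(P_i\circ g)}$ on $B_{ar}$, (\ref{eq_finite}) follows from (\ref{eq_hyp}).\\

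Now let $h$ be psh. If $\sigma_{\Lambda r}(h)=0$, then $h$ is constant on $B_{\Lambda r}$ and there is nothing to prove. Otherwise we normalize so that $M_0(h)=0$ and $\sigma_{\Lambda r}(h)=q$. Then $h\leq q\Lambda$ on $B_\Lambda$, so $h$ belongs to a fixed compact subset of $L^1_{loc}(B_\Lambda)$. The sets $g(B_0)$ and $g^2(B_0)$ have nonempty interior, and therefore
\begin{equation}\label{eq_base}
|M_0(h\circ g)|+|M_0(h\circ g^2)|\leq C.
\end{equation}

Put $T=\max(M_r(h\circ g^2),M_{br}(h))\geq0$, and take $z_0\in g(B_{ar})$ with $h(z_0)>-\infty$. The Ohsawa--Takegoshi theorem \cite{ot}, rescaled from the unit polydisk, gives a holomorphic function $\varphi$ on $B_{\Lambda r}$ with
$$\varphi(z_0)=e^{h(z_0)},\qquad\int_{B_{\Lambda r}}|\varphi|^2e^{-2h}\leq Ce^{2k\Lambda r}.$$
As $h\leq q\Lambda r$ on $B_{\Lambda r}$, we have $|\varphi|\leq Ce^{q\Lambda r}$ on $B_{\Lambda r-1}$. Let $P$ be the Taylor polynomial of $\varphi$ of degree $2q$ at the origin. For large $r$,
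$$|\varphi-P|\leq Ce^{q\Lambda r}\sum_{j>2q}e^{j(1-\Lambda r/2)}\leq1\qquad\text{on }B_{\Lambda r/2}.$$
Since $h\leq T$ on $B_{br}\cup g^2(B_r)$, the integral of $|P|^2$ over this set is at most $Ce^{2T+2k\Lambda r}$. By change of variables, the same bound holds for $\int_{B_r}|P\circ g^2|^2|J|^2$, where $J\not\equiv0$ is the Jacobian determinant of $g^2$.

Polynomials $Q,Q'$ of bounded degree satisfy $\sup_{B_r}|Q|^2\,\sup_{B_r}|Q'|^2\leq C\mean_{B_r}|QQ'|^2$. This follows from compactness when $r=0$, and from rescaling in general. We apply it on $B_r$ with $Q'=J$, and on $B_{br}$ with $Q'=1$. Thus the right hand side of (\ref{eq_finite}) is at most $Ce^{T+k\Lambda r}$, and
$$e^{h(z_0)}\leq1+|P(z_0)|\leq Ce^{T+k\Lambda r}.$$
In other words $M_{ar}(h\circ g)\leq T+k\Lambda r+C$. Dividing by $r$ and using (\ref{eq_base}), we obtain
$$a\,\sigma_{ar}(h\circ g)\leq\max\big(\sigma_r(h\circ g^2),\ b\,\sigma_{br}(h)\big)+k\Lambda+C/r.$$
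For large $r$ the error is at most $k\Lambda+1\leq\eta q=\eta\,\sigma_{\Lambda r}(h)$. \hfill$\square$

\subsection{Valuations at infinity}\label{subs_val}
For the rest of this section we assume that $d_n\leq D\lambda^n$ for all $n\geq0$.

A {\sl degree function} is a map $\delta:\cc[z]\to[-\infty,\infty)$ such that $-\delta$ is a semivaluation, trivial on $\cc$. We put $|\delta|=\max(0,\delta(z_1),\ldots,\delta(z_k))$, so that $\delta(P)\leq|\delta|\deg P$. The set $\V=\{|\delta|=1\}$ is compact for pointwise convergence and contains the usual degree $\deg$. Define
$$F\delta(P)=\lambda^{-1}\delta(P\circ f),\quad\text{so that}\quad|F^n\delta|\leq D|\delta|.$$
If $\delta$ is finite on nonzero polynomials, it extends to $\cc(z)$. The graded ring $\gr_\delta=\bigoplus_t\{\delta\leq t\}/\{\delta<t\}$ is then a domain of transcendence degree at most $k$, and each nonzero polynomial has an {\sl initial form} in it.

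We use the following standard facts; see \cite[\S\S3--5]{jm} for the general theory.
\begin{enumerate}
\item[(V1)] The transcendence degree of $\gr_\delta$ equals $k$ if and only if $-\delta$ is {\sl quasimonomial}, that is, monomial in local coordinates on a smooth birational model. This property is preserved by restriction to subfields. Such a valuation has a log discrepancy $A(\delta)\geq0$ with respect to $\pp^k$. A hypersurface of degree $e$ has log canonical threshold at least $1/e$, so
\begin{equation}\label{eq_izumi}
|\delta|\leq A(\delta),\qquad\delta(P)\geq-A(\delta)\deg P\quad(P\neq0).
\end{equation}
\item[(V2)] For quasimonomial $\delta$, the number $\tau(\delta)=(k+1)|\delta|-A(\delta)$ is the minimum of $\delta(\psi_1\cdots\psi_k/\Jac\psi)$ over algebraically independent tuples $\psi=(\psi_1,\ldots,\psi_k)$. The minimum is attained whenever the initial forms of the $\psi_i$ are algebraically independent. (In monomial coordinates, logarithmic derivations do not increase $\delta$, and one applies the Jacobian criterion to the initial forms.)
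\item[(V3)] Let $X$ be a smooth projective compactification of $\cc^k$ dominating $\pp^k$, with simple normal crossings boundary. The elements of $\V$ that are monomial along the boundary form a compact polyhedron $\Delta_X$, the dual complex. On each face, $A$ is affine and $\delta\mapsto\delta(P)$ is convex. There is a continuous retraction $r_X:\V\to\Delta_X$ with $r_X\delta\geq\delta$, and $A(r_X\delta)\leq A(\delta)$ for quasimonomial $\delta$.
\end{enumerate}
Let $\V(C)$ be the closure in $\V$ of the set of quasimonomial $\delta$ with $A(\delta)\leq C$. By (\ref{eq_izumi}), $\delta(P)\geq-C\deg P$ on $\V(C)$. For given $P$ and $C$,
\begin{equation}\label{eq_retract}
r_X\delta(P)=\delta(P)\quad\text{for all }\delta\in\V(C)\text{ and all sufficiently high }X.
\end{equation}
Indeed, it suffices that $X$ principalize the ideal generated by the homogenization of $P$ and by the $M$-th power of the equation of the hyperplane at infinity, with $M>(1+C)\deg P$.

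Let $J_n$ be the Jacobian determinant of $f^n$. For $\delta\in\V$ and $t\leq1$, put
$$\delta_t(P)=\max_I\big(\delta(\partial^IP)+t|I|\big),\qquad\delta_{-\infty}=\delta.$$
Equivalently $\delta_t(P)=\hat\delta(P(z+y))$, where $\hat\delta$ is the Gauss extension of $\delta$ to $\cc[z,y]$ with $\hat\delta(y_i)=t$. Then $\delta_t\in\V$ depends continuously on $(\delta,t)\in\V\times[-\infty,1]$, with $\delta_t\geq\delta$ and $\delta_1=\deg$. This contraction goes back to Berkovich \cite{ber}. The first part of the next lemma is a form of the Jacobian formula of \cite{fj1}.

\begin{lem}\label{lem_A}
If $\delta$ is quasimonomial, so is $F^n\delta$, and
\begin{equation}\label{eq_jac}
A(F^n\delta)\leq(k+1)|F^n\delta|+\lambda^{-n}A(\delta)-\lambda^{-n}\delta(J_n)\leq C_1A(\delta),
\end{equation}
where $C_1=(2k+1)D+1$. If moreover $\delta\in\V$, then $\delta_t$ is quasimonomial and $A(\delta_t)\leq A(\delta)$.
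\end{lem}

\begin{proof}
The assertions on quasimonomiality follow from (V1). If $\psi$ has independent initial forms for $F^n\delta$, then so does $\psi\circ f^n$ for $\delta$. By (V2) and the chain rule, $\lambda^n\tau(F^n\delta)=\tau(\delta)+\delta(J_n)$. This gives the first inequality. The second follows from (\ref{eq_izumi}) and $\deg J_n\leq kD\lambda^n$.

Applying (V2) on $\cc^{2k}$ to a tuple $(\psi(z),y)$ gives $\tau(\hat\delta)=\tau(\delta)+kt$. Applying it to a tuple $(\psi'(z+y),y)$, where $\psi'$ realizes $\tau(\delta_t)$, gives $\tau(\hat\delta)\leq\tau(\delta_t)+kt$. Hence $\tau(\delta)\leq\tau(\delta_t)$.
\end{proof}

For a finite dimensional space $E$ of polynomials, put $\delta(E)=\max_{Q\in E}\delta(Q)$. The maximum can be taken over a basis, so it is continuous in $\delta$.

\begin{lem}\label{lem_approx}
Let $P\neq0$, $c>0$, and let $q\geq c\deg P$ be an integer. There is a linear space $E$ of polynomials of degree at most $q$ such that
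$$c\,\delta(P)\leq\delta(E)\ \text{ on }\V,\qquad\delta(E)\leq c\,\delta(P)+C\ \text{ on }\V(C)\text{, for every }C.$$
\end{lem}

\begin{proof}
Let $\Gamma=c\operatorname{div}(P)+qH_\infty$, where $H_\infty$ is the hyperplane at infinity. This is an effective real divisor of degree $q$ on $\pp^k$. Let $\mathcal J$ be its multiplier ideal; see \cite[Chapter 9]{laz}. By Nadel vanishing and Castelnuovo--Mumford regularity, $\mathcal J\otimes\mathcal O(q)$ is generated by its space $E$ of global sections. For $\nu=-\delta$ with $\delta\in\V$, this gives
$$\nu(\mathcal J)=q-\delta(E),\qquad\text{while}\qquad\nu(\Gamma)=q-c\,\delta(P).$$
Subadditivity gives $\mathcal O(-\lceil j\Gamma\rceil)\subset\mathcal J(j\Gamma)\subset\mathcal J^j$. Letting $j\to\infty$, we get $\nu(\mathcal J)\leq\nu(\Gamma)$. For quasimonomial $\delta$, the definition of $\mathcal J$ gives $\nu(\mathcal J)\geq\nu(\Gamma)-A(\delta)$. The resulting bound extends to $\V(C)$ by continuity.
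\end{proof}

\begin{lem}\label{lem_uniform}
Let $P_n\neq0$ be polynomials with $\deg P_n=O(\lambda^n)$. Put $\varphi_n(\delta)=\lambda^{-n}\delta(P_n)$ and $\varphi=\limsup\varphi_n$. Given $C$ and $\e>0$, for every large $N_0$ there is $N\geq N_0$ such that
$$\varphi-\e\leq\max_{N_0\leq n\leq N}\varphi_n\leq\sup_{n\geq N_0}\varphi_n\leq\varphi+\e\qquad\text{on }\V(C).$$
In particular $\varphi$ is continuous on $\V(C)$.
\end{lem}

\begin{proof}
Take $M\geq C/\e$, and apply lemma \ref{lem_approx} to $P_n$ with $c=M\lambda^{-n}$ and with $q$ independent of $n$. Call $E_n$ the resulting spaces. The spaces $\sum_{n\geq N_0}E_n$ are finite dimensional and decrease with $N_0$. For large $N_0$ they are all equal to one space $E$, which is also a finite sum $\sum_{N_0\leq n\leq N}E_n$. The maximum and the supremum in the statement then lie between $\delta(E)/M-\e$ and $\delta(E)/M$. Letting $N_0\to\infty$ shows that $\varphi$ does too.
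\end{proof}

\subsection{A periodic valuation}

\begin{prop}\label{prop_periodic}
There are $C$, $N\geq1$ and $\delta\in\V(C)$ such that $F^N\delta=\delta$.
\end{prop}

\begin{proof}
On degree functions that are finite on nonzero polynomials, define
$$\theta(\delta)=\limsup|F^n\delta|,\qquad\vartheta(\delta)=\limsup\lambda^{-n}\delta(J_n).$$
Both functions are homogeneous, nondecreasing in $\delta$, and convex on the faces of every $\Delta_X$. Both are $F$-invariant; for $\vartheta$ this follows from $J_{n+1}=(J_n\circ f)J_1$. Lemma \ref{lem_uniform} applies to $J_n$ and to the components of $f^n$, so both are continuous on every $\V(C)$. Note that $\theta(\delta)\leq D|\delta|$, $\theta(\deg)\geq1$ and $\vartheta(\deg)\geq0$.

Put $C=(2k+5)DC_1+1$. For $\kappa\in[0,1]$, let $\chi=\vartheta+\kappa\theta$ and
$$\mathcal W=\{\delta\in\V\text{ quasimonomial}:\ A(\delta)<C,\ \theta(\delta)>1/3,\ \chi(\delta)\geq0\}.$$
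This set contains $\deg$. By (V3) and lemma \ref{lem_A}, it is stable under the maps $r_X$ and $\delta\mapsto\delta_t$.\\

We first show that $\mathcal W$ is a trapping region. Choose $N_0\leq N$ as in lemma \ref{lem_uniform}, with $\e=1/3$, for the sequences just mentioned. We also require that $\lambda^{-N_0}C\leq1/3$. These integers do not depend on $\kappa$. Let $\delta\in\mathcal W$. Then $|F^n\delta|\leq2\theta(\delta)$ for all $n\geq N_0$, and for some $n\in[N_0,N]$
$$\lambda^{-n}\delta(J_n)\geq\vartheta(\delta)-1/3\geq-2\theta(\delta).$$
For this $n$, the first inequality of (\ref{eq_jac}) gives $A(F^n\delta)\leq(2k+5)\theta(\delta)$. Applying (\ref{eq_jac}) to $F^n\delta$, we get $A(F^N\delta)\leq C_1(2k+5)\theta(\delta)$. Moreover $\theta(\delta)=\theta(F^N\delta)\leq D|F^N\delta|$. So $\Phi(\delta)=F^N\delta/|F^N\delta|$ is well defined and continuous on $\mathcal W$, and its values satisfy
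\begin{equation}\label{eq_trap}
A\leq C-1,\qquad\theta\geq1/2,\qquad\chi\geq0.
\end{equation}

Fix $X$ and let $W_X=\mathcal W\cap\Delta_X$. The homotopy $r_X(\delta_t)$ shows that $W_X$ is contractible. Since $r_X$ preserves the conditions (\ref{eq_trap}), the map $r_X\circ\Phi$ sends $W_X$ into a compact subset of itself.

We now choose $\kappa$, depending on $X$, so that $W_X$ is an absolute neighborhood retract. For a given face there is at most one $\kappa$ such that $\chi$ is nonnegative on the face and vanishes at a point of it where $\theta>0$. Take $\kappa$ different from these finitely many values. Near a point with $\chi>0$, the set $W_X$ is open in $\Delta_X$. Let $x\in W_X$ satisfy $\chi(x)=0$. By the choice of $\kappa$, the smallest face containing $x$ has a point $y$ with $\chi(y)<0$. A neighborhood of $x$ in $\Delta_X$ is parametrized by $x'+s(y-x)$, where $|s|$ is small and $x'$ ranges in a transverse polyhedron through $x$. By convexity and continuity, $\chi$ is strictly decreasing in $s$ on a small such neighborhood. Hence $W_X$ is locally given by $s\leq s(x')$, where $s(\cdot)$ is continuous. In all cases $W_X$ is locally homeomorphic to a polyhedron, so it is an absolute neighborhood retract.

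On a contractible absolute neighborhood retract, every continuous self-map with relatively compact image has a fixed point \cite{gd}. We obtain $\delta_X\in W_X$ with $r_X\Phi(\delta_X)=\delta_X$. Let $\delta\in\V(C)$ be a cluster point of the net $(\delta_X)$. By (\ref{eq_retract}), for each $P$ we have $\Phi(\delta_X)(P)=\delta_X(P)$ when $X$ is high enough. Hence $F^N\delta=|F^N\delta|\,\delta$. As $\theta$ is invariant and $\theta(\delta)\geq1/3$, the factor $|F^N\delta|$ equals $1$.
\end{proof}

\subsection{Leading coefficients}\label{subs_leading}
We can now prove theorem \ref{thm_lower}. Replacing $f$ by $f^N$, we assume that $F\delta=\delta$, with $\delta\in\V(C)$. In general $\delta$ is not quasimonomial, so Cauchy's inequalities are not available for it. We first replace it by a monomial valuation which sees the same leading terms along the orbit.

Choose polynomials $\phi=(\phi_1,\ldots,\phi_p)$ whose initial forms are a transcendence basis of $\gr_\delta$, where $\phi_1$ is a coordinate with $\delta(\phi_1)=1$. (This $p$ is unrelated to the index of \S\ref{sec_scale}.) The initial form of $\phi_i\circ f$ is algebraic over this basis. So there is a polynomial $R_i(T_1,\ldots,T_p,T)$, of positive degree in $T$ and homogeneous of some weight $\omega_i$ for the weights $\delta(\phi_1),\ldots,\delta(\phi_p),\lambda\delta(\phi_i)$, such that
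$$\delta\big(R_i(\phi,\phi_i\circ f)\big)<\omega_i.$$

\begin{lem}\label{lem_exact}
If $X$ is high enough, $v=r_X\delta$ has the following properties.
\begin{enumerate}[i.]
\item $v(\phi_i\circ f^n)=\lambda^n\delta(\phi_i)$ for all $i$ and $n$.
\item Let $\xi_{i,n}\in\gr_v$ be the initial form of $\phi_i\circ f^n$. The field $L$ generated over $\cc$ by the $\xi_{i,n}$ has a $\cc$-endomorphism sending each $\xi_{i,n}$ to $\xi_{i,n+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $q\geq\max\deg\phi_i$ be a large integer. Apply (\ref{eq_retract}) to a basis, adapted to $\delta$, of the polynomials of degree at most $q$. Since $v\geq\delta$, we get $v=\delta$ on all these polynomials. Lemma \ref{lem_approx}, with $c=q/\deg P$, then gives $v(P)\leq\delta(P)+(C/q)\deg P$ for every $P\neq0$. Therefore $v_n=F^nv$ satisfies
$$\delta(P)\leq v_n(P)\leq\delta(P)+\frac{CD}q\deg P\qquad\text{for all }n.$$
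If $q$ is large enough, it follows that
\begin{equation}\label{eq_rel}
v_n\big(R_i(\phi,\phi_i\circ f)\big)<\omega_i\qquad\text{for all }i\text{ and }n.
\end{equation}

We show by induction that $v_n(\phi_i)=\delta(\phi_i)$ for all $i$. This is true for $n=0$. If it is true for $n$, then $v_n=\delta$ on $\cc[\phi]$, because $v_n\geq\delta$ and $\delta$ is monomial in $\phi$. Suppose that $v_n(\phi_i\circ f)>\lambda\delta(\phi_i)$. Then in $R_i(\phi,\phi_i\circ f)$ the term of highest degree in $T$ strictly dominates the others for $v_n$, and its value exceeds $\omega_i$. This contradicts (\ref{eq_rel}). Hence $v_{n+1}(\phi_i)=\delta(\phi_i)$, and item i.\ follows.

Let $S=\cc[T_{i,n}:1\leq i\leq p,\ n\geq0]$, where $T_{i,n}$ has weight $\lambda^n\delta(\phi_i)$. Sending $T_{i,n}$ to the initial form of $\phi_i\circ f^n$ defines graded homomorphisms $S\to\gr_v$ and $S\to\gr_\delta$. Their kernels $I_v$ and $I_\delta$ are prime, and $I_v\subset I_\delta$ since $\delta\leq v$. For fixed $n$ the $\xi_{i,n}$ are algebraically independent, as $v_n=\delta$ on $\cc[\phi]$. By (\ref{eq_rel}), each $\xi_{i,n+1}$ is algebraic over them. So $S/I_v\to S/I_\delta$ is a surjection between domains of the same finite transcendence degree $p$, which forces $I_v=I_\delta$.

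Since $F\delta=\delta$, an element of $S$ belongs to $I_\delta$ if and only if its image under the shift $T_{i,n}\mapsto T_{i,n+1}$ does. The shift thus induces an injective endomorphism of $S/I_v$, hence an endomorphism of its fraction field $L$.
\end{proof}

Put $Q_n=\phi_1\circ f^n$ and $\xi_n=\xi_{1,n}$. Thus $Q_n$ is a component of $f^n$, and $v(Q_n)=\lambda^n$.

The valuation $-v$ is monomial along a stratum $Z$ of the boundary of $X$, with positive weights $\alpha=(\alpha_1,\ldots,\alpha_l)$. Take an affine neighborhood $X_0$ of a general point of $Z$, with \'etale coordinates $(x,w)$, in which the boundary is $\{x_1\cdots x_l=0\}$ and $Z$ is $\{x=0\}$. Fix $\beta\in\mathbb N^l$ such that all the functions $x^\beta z_i$ are regular on $X_0$. We have expansions
$$Q_n=\sum_{I\geq-d_n\beta}c_{n,I}(w)\,x^I,\qquad\xi_n=\sum_{\alpha\cdot I=-\lambda^n}c_{n,I}(w)\,x^I.$$
In this way $L$ becomes a subfield of the function field of $Z\times(\cc^*)^l$.

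The conditions $I\geq-d_n\beta$ and $\alpha\cdot I\leq0$ show that the exponents in $\xi_n$ are $O(\lambda^n)$. The function $x^{d_n\beta}Q_n$ has degree $O(\lambda^n)$ in a fixed set of generators of $\mathcal O(X_0)$. The coefficients of $\xi_n$ are obtained from it by applying $O(\lambda^n)$ derivations $\partial/\partial x_i$ and restricting to $Z$. Each derivation raises the degree by a bounded amount. Hence, on a fixed smooth projective model $Y$ of $Z\times(\cc^*)^l$, the polar divisor of $\xi_n$ is at most $O(\lambda^n)$ times a fixed divisor.

As a subfield of $\cc(Y)$, the field $L$ is finitely generated. Write $L=\cc(Y')$ with $Y'$ smooth and projective of dimension $p$. We may assume that $\pi:Y\to Y'$ is a morphism. By lemma \ref{lem_exact} there is a dominant rational self-map $g$ of $Y'$ with $\xi_{n+1}=\xi_n\circ g$. Let $H$ and $H'$ be ample on $Y$ and $Y'$. Intersecting with $(\pi^*H')^{p-1}H^{k-p}$ shows that the polar divisor of $\xi_n$ on $Y'$ also has degree $O(\lambda^n)$.

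Let $m_n$ be the mean of $\log|\xi_n|$ on $Y'$, for a K\"ahler volume form. The Laplacian of $\log|\xi_n|$ has mass $O(\lambda^n)$ by the Lelong--Poincar\'e formula, so
\begin{equation}\label{eq_L1}
\big\Vert\log|\xi_n|-m_n\big\Vert_{L^1(Y')}=O(\lambda^n).
\end{equation}
Let $\nu$ be a smooth probability measure supported in a ball on which $g$ is biholomorphic. Then $\nu$ and $g_*\nu$ have bounded densities, and $\int\log|\xi_{n+1}|\,d\nu=\int\log|\xi_n|\,d(g_*\nu)$. By (\ref{eq_L1}), $m_{n+1}-m_n=O(\lambda^n)$. Since $\lambda>1$, summation gives $m_n=O(\lambda^n)$. Using (\ref{eq_L1}) again, on any fixed nonempty open subset of $Y'$ the supremum of $\log|\xi_n|$ is at least $-O(\lambda^n)$. The same then holds on $Y$.

Fix a small coordinate ball $\Omega\Subset Z\cap X_0$, and apply this to the open set $\{w\in\Omega,\ 1/2<|x_i|<2\}$. The exponents in $\xi_n$ being $O(\lambda^n)$, we find a constant $C'$ such that for every $n$ there are $w\in\Omega$ and $I$ with
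$$\alpha\cdot I=-\lambda^n,\qquad|c_{n,I}(w)|\geq e^{-C'\lambda^n}.$$
Fix $t\geq C'+1$ so large that $\{w\in\overline\Omega,\ |x_i|\leq e^{-t\alpha_i}\}$ lies in our coordinate chart. The tori $\{|x_i|=e^{-t\alpha_i}\}\times\{w\}$, $w\in\overline\Omega$, form a compact subset of $\cc^k$, contained in some $B_r$. Cauchy's inequality on these tori gives
$$\sup_{B_r}|Q_n|\geq|c_{n,I}(w)|\,e^{t\lambda^n}\geq e^{\lambda^n}.$$
This proves theorem \ref{thm_lower}. \hfill$\square$

\section{Some consequences}\label{sec_appl}

\subsection{A dynamical characterization of $\lambda_1$}
By Theorem \ref{main} and (\ref{eq_upper}), which also holds when $\lambda=1$, the first dynamical degree of a dominant polynomial mapping is its largest escape rate. In particular $\lambda>1$ if and only if some orbit goes to infinity doubly exponentially fast. It also follows that $\lambda$ is invariant under conjugacy by homeomorphisms $\Psi$ of $\cc^k$ such that $\Psi$ and $\Psi^{-1}$ have polynomial growth.

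The intermediate rates found in \cite{dds} are always confined to $\{G=0\}$. The bound $R^{2k-c}$ on the volume of this set has the right form, as the mapping $(z^2,w)$ shows.

\subsection{Julia sets}
The function of theorem \ref{thm_green} is nonnegative and not constant, so $T=dd^cG$ is a nonzero positive closed current with $f^*T=\lambda T$. Suppose that the iterates $f^n:\cc^k\to\pp^k$ are equicontinuous at a point. On a fixed ball around it, each $u_n$ is then pluriharmonic up to a uniformly bounded error. The weights in the proof of theorem \ref{thm_green} satisfy $\sum w_n=O(\e)$, so $T$ vanishes on this ball. Thus $T$ is carried by the Julia set, and the Julia set meets $\cc^k$ whenever $\lambda>1$.

\subsection{Polynomial automorphisms}
Let $f$ be a polynomial automorphism with $\lambda_1(f)>1$. Then $\lambda_1(f^{-1})=\lambda_{k-1}(f)>1$ by log-concavity. So $f$ has both a forward and a backward Green function, as H\'enon mappings do. In $\cc^3$, one of $f$ and $f^{-1}$ satisfies $\lambda_1^2>\lambda_2$, so at least one of the two functions can be taken with logarithmic growth.

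The forward Green function vanishes on bounded orbits. Hence the basin of an attracting fixed point of $f$ is never the whole space: it is a Fatou--Bieberbach domain of density zero.

\end{document}
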